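# A short proof of the Gelfand–Kirillov bound for $p$-adic Banach representations with infinitesimal character

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a $p$-adic field with $p>2$. Sorgdrager proved that an admissible Banach representation of $\mathrm{GL}_2(K)$, or of the quaternion units over $K$, has Gelfand–Kirillov dimension at most $[K:\mathbf Q_p]$ if it has an infinitesimal character. We give a short proof based on the Artin–Rees argument and Mahler expansions. It treats both groups at once and includes $p=2$. A supplement extends the bound to all inner forms of $\mathrm{GL}_n$.

## 1. Introduction

Let $K$ and $L$ be finite extensions of $\mathbf Q_p$. Lie algebras and locally analytic vectors are taken over $\mathbf Q_p$. Let $\Pi$ be an admissible $L$-Banach representation of a $p$-adic Lie group $G$ with Lie algebra $\mathfrak g$. We write $\mathrm{GK}(\Pi)$ for its Gelfand–Kirillov dimension. We say that $\Pi$ *has an infinitesimal character* if the centre of $U(\mathfrak g_L)$ acts on $\Pi^{\rm la}$ by scalars.

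**Theorem A.** *Let $p$ be any prime. Let $G$ be $\mathrm{GL}_2(K)$ or $D^\times$, where $D$ is the quaternion division algebra over $K$. If $\Pi$ has an infinitesimal character, then $\mathrm{GK}(\Pi)\le[K:\mathbf Q_p]$.*

### Previous work

For reductive $G$ with flag variety of dimension $d_G>0$, Dospinescu, Paškūnas and Schraen proved $\mathrm{GK}(\Pi)<2d_G$ under the same hypothesis. They asked whether $\mathrm{GK}(\Pi)\le d_G$ [DPS, Thm. 6.1, Rem. 6.2].

Sorgdrager proved Theorem A for $p>2$ [S1, Thm. 6.2]. In the spirit of [BHHMS], he shows that a graded module attached to the reduction of $\Pi$ is killed by a power of a "Casimir ideal". His proof has five parts:

1. filtered distribution algebras $D_r(H,L)$, Lazard's isomorphism, and a comparison of the filtrations for $H$ and $H^{p^N}$ (§§2–4);
2. a torsion-freeness theorem for graded modules at radii near $1$, which extends an argument of [ST2] (§5);
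3. an induction along a sequence of radii, which extracts the coefficients of the Casimir symbol one at a time (§6.7);
4. explicit $p$-valuations for each of the two groups, and valuation estimates for the idempotents of $L\otimes K$ (§§6.2–6.6);
5. a bound for the Krull dimension of the quotient by the Casimir ideal (Lemma 6.6).

Zhao [Z] starts from Sorgdrager's annihilation result and replaces part 5 by finiteness over a ramified torus. He also proves that equality holds when $p>2$ and $\Pi$ is infinite-dimensional. Sorgdrager's thesis [S2] proves the annihilation result for Hecke eigenspaces in mod $p$ cohomology; see the account in [DLLM].

### What is new

Sections 2 and 3 contain the whole proof of Theorem A. We keep Sorgdrager's idea of using the coefficients of a Casimir symbol for unequal weights, but we use no result of [S1], [S2], [Z] or [ST2]. There are three simplifications.

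* **Parts 1–3 are replaced by one lifting lemma and its direct application.** We lift a mod $p$ vector to a vector with rapidly decreasing Mahler coefficients, apply the differential equation, and reduce mod $p$. Any coefficient of the symbol is obtained in a single step. No distribution algebra or $p$-valuation occurs.
* **Part 4 disappears.** We choose a convenient basis of the dual of $\mathfrak g$ and let it determine the open subgroup. One formula then covers both groups and every $K$.
* **Part 5 disappears.** Multiplying half of that basis by $p$ makes the equations triangular. All but $[K:\mathbf Q_p]$ of the variables then act nilpotently.

To my knowledge the case $p=2$ is new. So is the following result for $n\ge3$, which answers the question of [DPS] for these groups. It is proved in §4 and is not needed for Theorem A.

**Theorem B.** *Let $p$ be any prime and let $G=A^\times$, where $A$ is a central simple $K$-algebra of dimension $n^2$. If $\Pi$ has an infinitesimal character, then $\mathrm{GK}(\Pi)\le[K:\mathbf Q_p]\,n(n-1)/2$.*

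### Standard facts

Let $\mathcal O$, $\varpi$, $k$ be the ring of integers, a uniformizer and the residue field of $L$. Normalize the valuation by $v(p)=1$. Bars denote reduction modulo $\varpi$. We use four standard facts.

**(F1) Small subgroups** [DDMS, Chs. 3, 4, 8, 9]. Fix $c\ge1$. After multiplying a given basis $X_1,\dots,X_d$ of $\mathfrak g$ by a large power of $p$, the set $H=\exp(\sum\mathbf Z_pX_i)$ is a uniform open subgroup in which every commutator is a $p^c$-th power. With $h_i=\exp X_i$, the map $t\mapsto h_1^{t_1}\cdots h_d^{t_d}$ is a chart $\mathbf Z_p^d\to H$.

**(F2) Duality** [ST1]. Let $\Lambda=\mathcal O[[H]]$, with maximal ideal $\mathfrak m$. Let $\Pi^\circ$ be an $H$-stable unit ball of $\Pi$. Then $M=\mathrm{Hom}_{\mathcal O}(\Pi^\circ,\mathcal O)$ is a finitely generated right $\Lambda$-module, $\varpi$-torsion-free and $\mathfrak m$-adically compact. Moreover $\Pi^\circ$ is the set of continuous $\mathcal O$-linear maps $\phi:M\to\mathcal O$, with $(h\phi)(m)=\phi(mh)$.

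**(F3) Dimension.** $\mathrm{GK}(\Pi)$ is the degree of polynomial growth of $n\mapsto\dim_k\overline M/\overline M\mathfrak m^n$. This agrees with the definition by Ext groups; see [DPS, Prop. 3.5]. It does not depend on $H$ and is unchanged by a finite extension of $L$.

**(F4) Mahler series** [A]. Suppose that the norms of vectors $\phi_\alpha$ in a Banach space decrease exponentially with $|\alpha|$. Then $\sum_\alpha\binom t\alpha\phi_\alpha$ is locally analytic on $\mathbf Z_p^d$ and can be differentiated term by term.

## 2. Reducing a differential equation modulo $p$

In this section $G$ is any $p$-adic Lie group and $\Pi$ is any admissible Banach representation. Fix a basis $X_1,\dots,X_d$ of $\mathfrak g$, scaled as in (F1) with $c=2p$. Fix real *weights*
$$\frac1{p-1}<\omega_i<\frac p{p-1}\qquad(1\le i\le d).\tag{1}$$
Put $b_i=h_i-1$. For a multi-index $\alpha$, write $b^\alpha=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$ and $\omega\alpha=\sum\omega_i\alpha_i$.

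### The filtration

Put also $b_0=\varpi$, with weight $\omega_0=1$, so that $\mathfrak m=\sum_{i=0}^d\Lambda b_i$. For $s\in\mathbf R$ let
$$M_s=\sum_W MW,$$
where $W$ runs over the words in $b_0,\dots,b_d$ of total weight at least $s$. Thus $M_s=M$ for $s\le0$, and the filtration has finitely many jumps below any bound. Put $M_{>s}=\bigcup_{s'>s}M_{s'}$.

All weights lie in $[\frac1{p-1},2]$, so
$$M_{2n}\subset M\mathfrak m^n\subset M_{n/(p-1)}.$$
Hence the $M_s$ are open and define the topology of $M$. They are stable under the $h_i$, so they are $\Lambda$-submodules, and $M_s\mathfrak m\subset M_{s+1/(p-1)}$.

If $g\in H$ and $g-1\in\mathfrak m^n$ with $n\geq1$, then $g^p-1\in\mathfrak m^{n+1}$. Commutators are $p^{2p}$-th powers, so $b_ib_j-b_jb_i\in\mathfrak m^{2p+1}$. This element therefore maps $M_s$ into $M_{>s+\omega_i+\omega_j}$.

It follows that $\operatorname{gr}M=\bigoplus_sM_s/M_{>s}$ is a graded module over the commutative ring $k[x_0,\dots,x_d]$, where $x_i$ has degree $\omega_i$ and acts by $b_i$. It is generated by its degree $0$ part, which is finite-dimensional.

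Give $\overline M$ the image filtration. Then $\operatorname{gr}\overline M$ is a module over $S=k[x_1,\dots,x_d]$, again generated in degree $0$. Define the radical ideal
$$I=\{P\in S:\ P\text{ acts nilpotently on }\operatorname{gr}\overline M\}.$$
Then
$$\mathrm{GK}(\Pi)\le\dim S/I.\tag{2}$$
Indeed, $\overline M/\overline M\mathfrak m^n$ is a quotient of $\overline M/\overline M_{2n}$. The graded pieces of the latter are spanned by the degree $0$ part times monomials with fewer than $2(p-1)n$ factors. Their total dimension is thus $O(n^{\dim S/I})$, and (F3) applies.

### Lifting vectors

**Lemma 1.** *There is $\epsilon>0$ with the following property. For every $R\in\mathbf R$, every linear form $\bar\phi:\overline M/\overline M_{>R}\to k$ lifts to some $\phi\in\Pi^\circ$ such that*
$$v(\phi(m))\ge\epsilon(s-R)\qquad\text{for all }s\in\mathbf R,\ m\in M_s.\tag{3}$$

*Proof.* We begin with the Artin–Rees argument. The images of the $\varpi M\cap M_s$ form a graded submodule of $\operatorname{gr}M$. By Hilbert's basis theorem it is generated in degrees at most some $C>0$. Hence
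$$\varpi M\cap M_s\subset\varpi M_{s-C}+(\varpi M\cap M_{>s}).$$
Iterating, and using that $\varpi M_{s-C}$ is closed, we get
$$\varpi M\cap M_s\subset\varpi M_{s-C}\qquad\text{for all }s.\tag{4}$$

For each $s$, choose elements of $M_s$ that map to a basis of $\overline M_s/\overline M_{>s}$, and say that they have degree $s$. List all the chosen elements as $m_1,m_2,\dots$. Every element of $\overline M$ is uniquely a convergent sum $\sum\bar c_j\bar m_j$. Since $M$ is compact and $\varpi$-torsion-free, every element of $M$ is uniquely a sum $\sum c_jm_j$ with $c_j\in\mathcal O$.

Let $\phi(m_j)$ be any lift of $\bar\phi(\bar m_j)$ if $\deg m_j\le R$, and let $\phi(m_j)=0$ otherwise. Put $\phi(\sum c_jm_j)=\sum c_j\phi(m_j)$. This is a linear form lifting $\bar\phi$.

Let $s>R$. An element of $M_s$ is the sum of a series $\sum_{\deg m_j\ge s}c_jm_j$, which $\phi$ kills, and an element of $\varpi M\cap M_s$. So (4) gives
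$$\phi(M_s)\subset\varpi\,\phi(M_{s-C}).$$
As (3) is trivial for $s\le R$, it follows by induction with $\epsilon=v(\varpi)/C$. In particular $\phi$ is continuous, so $\phi\in\Pi^\circ$. ∎

### Symbols

The *symbol* of an element $\Delta=\sum_{|\beta|\le r}a_\beta X_1^{\beta_1}\cdots X_d^{\beta_d}$ of $U(\mathfrak g_L)$ of order $r$ is the polynomial $\sum_{|\beta|=r}a_\beta x^\beta$.

**Proposition 2.** *Suppose that $\Delta$ kills $\Pi^{\rm la}$. Let $s\in\mathbf R$ satisfy $v(a_\beta)+\omega\beta\ge s$ whenever $|\beta|=r$. Then $I$ contains*
$$P=\sum_{|\beta|=r,\ \omega\beta=s}\bar a_\beta x^\beta .$$

*Proof.* Let $q>1/\epsilon$ be a large power of $\#k$, and put $R=qs$. Expand
$$q^r\sum_{|\beta|\le r}a_\beta\prod_i\log(1+T_i)^{\beta_i}=\sum_\alpha c_\alpha T^\alpha\quad\text{in }L[[T_1,\dots,T_d]].\tag{5}$$

*Step 1: the coefficients.* Call $v(c)+\omega\alpha/q$ the *value* of a term $cT^\alpha$. Values add under multiplication. In
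$$q\log(1+T_i)=\sum_{n\ge1}(-1)^{n-1}\frac qn\,T_i^n,$$
a term with $v(n/q)=j$ has value at least $p^j\omega_i-j$, with equality only if $n=p^jq$. The successive differences of $j\mapsto p^j\omega_i-j$ are $p^j(p-1)\omega_i-1$. By (1) they are negative for $j<0$ and positive for $j\ge0$. So the term $\pm T_i^q$ has value $\omega_i$, and every other term has larger value.

In (5), the summands with $|\beta|<r$ have a spare factor $q$. For large $q$, all their terms therefore have value greater than $s$. So (5) equals $\pm\sum_{|\beta|=r}a_\beta T^{q\beta}$ plus terms of value greater than $s$. Since $a^q=a$ for $a\in k$, we obtain
$$v(c_\alpha)\ge\frac{R-\omega\alpha}q\quad\text{for all }\alpha,\qquad\qquad\sum_{\omega\alpha=R}\bar c_\alpha x^\alpha=\pm P^q.\tag{6}$$

*Step 2: the equation.* Take any linear form $\bar\phi$ on $\overline M/\overline M_{>R}$ and lift it by Lemma 1. The orbit map of $\phi$ is
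$$h_1^{t_1}\cdots h_d^{t_d}\phi=\sum_\alpha\binom t\alpha b^\alpha\phi .$$
By (3), $v(\phi(mb^\alpha))\ge\epsilon(\omega\alpha-R)$ for all $m\in M$. So the $b^\alpha\phi$ decrease exponentially, and $\phi\in\Pi^{\rm la}$ by (F4).

Differentiate at $t=0$, using $\sum\binom t\alpha T^\alpha=\prod(1+T_i)^{t_i}$. This gives $q^r\Delta\phi=\sum c_\alpha b^\alpha\phi$. Therefore
$$\sum_\alpha c_\alpha\,\phi(mb^\alpha)=0\qquad\text{for all }m\in M.$$
A term with $\omega\alpha<R$ has positive valuation by (6). A term with $\omega\alpha>R$ has valuation at least $(\epsilon-1/q)(\omega\alpha-R)>0$. Reducing modulo $\varpi$ gives
$$\bar\phi\Big(\sum_{\omega\alpha=R}\bar c_\alpha\,\bar m\,b^\alpha\Big)=0 .$$
Since $\bar\phi$ is arbitrary, the sum in parentheses lies in $\overline M_{>R}$. By (6), $P^q$ kills the degree $0$ part of $\operatorname{gr}\overline M$. It therefore kills all of $\operatorname{gr}\overline M$. ∎

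## 3. Proof of Theorem A

Let $\pi$, $e$, $f$ be a uniformizer, the ramification index and the residue degree of $K$. Let $\theta_1,\dots,\theta_f\in\mathcal O_K$ lift an $\mathbf F_p$-basis of the residue field. Enlarge $L$ so that it contains a normal closure of $K$.

Write $G=A^\times$, so that $\mathfrak g=A$. In both cases $A$ has a $K$-basis $1,u,w,uw$ with
$$u^2=\pi,\qquad w^2=\eta\in\mathcal O_K^\times,\qquad uw=-wu.$$
For $M_2(K)$ take $\eta=1$. For $D$ take $\eta$ such that $K(\sqrt\eta)$ is the unramified quadratic extension. Let $\tau:A\to K$ be the coefficient of $1$, which is half the reduced trace.

**Basis and weights.** Let $(Y_\mu)$ be the $\mathbf Q_p$-basis of $A$ formed by the elements
$$\theta_lu^iw\quad\text{and}\quad p\,\theta_lu^i\qquad(1\le l\le f,\ \ 0\le i<2e).$$
Let $(X_\mu)$ be the dual basis for the pairing $\mathrm{Tr}_{K/\mathbf Q_p}\tau(XY)$, multiplied by a large power of $p$. We apply §2 to $(X_\mu)$.

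Write $y_{l,i}$ and $z_{l,i}$ for the variables $x_\mu$ that correspond to $\theta_lu^iw$ and $p\theta_lu^i$. Give both of them the weight
$$\gamma-\frac i{2e},\qquad\text{where }\gamma=\frac p{p-1}-\frac1{4e}.$$
These weights satisfy (1).

**Two central elements.** Fix an embedding $\rho:K\to L$ and use it to view $K$ inside $L$. The tensor $\sum Y_\mu\otimes X_\mu$ is invariant under conjugation by $G$. Hence
$$Z=\sum_\mu\tau(Y_\mu)X_\mu,\qquad\Omega=\sum_{\mu,\nu}\tau(Y_\mu Y_\nu)X_\mu X_\nu$$
are central in $U(\mathfrak g_L)$. They act on $\Pi^{\rm la}$ by scalars $\lambda_Z$ and $\lambda_\Omega$.

Put $y_i=\sum_l\rho(\theta_l)y_{l,i}$ and $z_i=\sum_l\rho(\theta_l)z_{l,i}$. We have $\tau(u^{2m})=\pi^m$ and $\tau(u^{2m+1})=\tau(u^iw)=0$. So the symbols of $Z$ and $\Omega$ are
$$p\sum_{m=0}^{e-1}\pi^mz_{2m}\qquad\text{and}\qquad\sum_{m=0}^{2e-1}\pi^m\sum_{i+j=2m}\big((-1)^i\eta\,y_iy_j+p^2z_iz_j\big).$$

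**Reduction.** The polynomial multiplying $\pi^m$ has weight $\gamma-m/e$ in the first sum and $2\gamma-m/e$ in the second, while $v(\pi^m)=m/e$. So for each $m$, Proposition 2 applies to
$$\frac{Z-\lambda_Z}{p\pi^m}\ \text{ with }s=\gamma-\frac me,\qquad\text{and to}\qquad\frac{\Omega-\lambda_\Omega}{\eta\pi^m}\ \text{ with }s=2\gamma-\frac me.$$
It gives
$$\bar z_{2m}\in I\quad(0\le m<e),\qquad\qquad\sum_{i+j=2m}(-1)^i\bar y_i\bar y_j\in I\quad(0\le m<2e).$$
The last sum is $\pm\bar y_m^2$ plus terms divisible by some $\bar y_i$ with $i<m$. Since $I$ is radical, induction on $m$ shows that every $\bar y_m$ lies in $I$.

**Conclusion.** Now let $\rho$ vary. All $f$ embeddings of the residue field of $K$ into $k$ occur, so the matrix $\big(\overline{\rho(\theta_l)}\big)_{\rho,l}$ has rank $f$. Hence $I$ contains every $y_{l,i}$, and every $z_{l,i}$ with $i$ even.

Thus $S/I$ is generated by the $ef$ variables $z_{l,i}$ with $i$ odd. By (2), $\mathrm{GK}(\Pi)\le ef=[K:\mathbf Q_p]$. ∎

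*Remark.* The $X_\mu$ attached to the remaining variables span $Ku$. This is the Lie algebra of the ramified torus used by Zhao [Z].

## 4. Supplement: proof of Theorem B

For general $n$ we combine Proposition 2 with a dimension estimate. The proof of the estimate follows the idea that the global nilpotent cone is isotropic [L, G].

Let $V$ be the space of matrices $\xi(t)=\xi_0+\xi_1t+\dots+\xi_et^e\in M_n(\bar k[t])$ with $\xi_0$ upper triangular and $\xi_e$ strictly lower triangular. Here $\bar k$ is an algebraic closure of $k$. Let $N\subset V$ be the closed set of nilpotent matrices.

**Lemma 3.** $\dim N\le e\,n(n-1)/2$.

*Proof.* Let $F$ be the function field of an irreducible component $N'$ of $N$, and let $\xi\in M_n(F[t])$ be its generic point. Extend $d:F\to\Omega^1_{F/\bar k}$ to $F(t)$ by $dt=0$. Let $B\subset\mathrm{GL}_n$ be the upper triangular subgroup. Choose $g\in\mathrm{GL}_n(F(t))$ with $g^{-1}\xi g$ strictly upper triangular, and put
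$$\vartheta=\operatorname{tr}(\xi\,dg\,g^{-1})\in\Omega^1_{F/\bar k}\otimes_FF(t).$$

Replacing $g$ by $gb$ with $b\in B(F(t))$ changes $\vartheta$ by $\operatorname{tr}(g^{-1}\xi g\,db\,b^{-1})=0$. The rings $F[t]$ and $F[1/t]$ are principal ideal domains, so such a replacement can put $g$ in $\mathrm{GL}_n(F[t])$, or in $\mathrm{GL}_n(F[1/t])$. The first choice shows that $\vartheta$ is a polynomial in $t$. The second shows that its degree is at most $e$.

With the first choice, write $g(0)=b'wb$ by the Bruhat decomposition, with $b,b'\in B(F)$ and $w$ a permutation matrix. The factor $b$ contributes nothing, as above. So $\vartheta(0)=\operatorname{tr}(\xi_0\,db'\,b'^{-1})$. This is zero, because $\xi_0$ is nilpotent and hence strictly upper triangular. The same argument at $t=\infty$, with $b'$ lower triangular, shows that the coefficient of $t^e$ in $\vartheta$ is zero.

Thus $\vartheta/t$ is a polynomial of degree at most $e-2$. Choose distinct $t_1,\dots,t_e\in\bar k^\times$. Lagrange interpolation gives
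$$\sum_i\kappa_i\,\vartheta(t_i)=0,\qquad\text{where }\kappa_i^{-1}=t_i\prod_{j\ne i}(t_i-t_j).\tag{7}$$

The trace pairing identifies $\mathcal T=T^*(\mathrm{GL}_n/B)$ with the variety of pairs $(x,gB)$ such that $g^{-1}xg$ is strictly upper triangular. Its Liouville form is $\lambda=\operatorname{tr}(x\,dg\,g^{-1})$. Taking $g\in\mathrm{GL}_n(F[t])$, the pairs $(\xi(t_i),g(t_i)B)$ define a rational map $N'\dashrightarrow\mathcal T^e$.

The linear map $\xi\mapsto(\xi(t_i))_i$ is injective on $V$, since each entry of $\xi$ is a polynomial of degree less than $e$, or $t$ times such a polynomial. So the rational map is generically injective on tangent spaces. By (7) it pulls the symplectic form $\sum\kappa_i\,\mathrm{pr}_i^*d\lambda$ back to zero. Hence $\dim N'\le\frac12\dim\mathcal T^e=e\,n(n-1)/2$. ∎

*Proof of Theorem B.* By the description of the Brauer group of $K$, the algebra $A$ is cyclic:
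$$A=\bigoplus_{i=0}^{n-1}Eu^i,\qquad u^n=\pi,\qquad ux=\sigma(x)u\quad(x\in E).$$
Here $E$ is an unramified Galois $K$-algebra with group $\langle\sigma\rangle\cong\mathbf Z/n$. It need not be a field: for $M_n(K)$ it is $K^n$. Enlarge $L$ so that $E\otimes_{\mathbf Q_p}L$ is split.

Let $\theta_1,\dots,\theta_{nf}\in\mathcal O_E$ lift an $\mathbf F_p$-basis of $\mathcal O_E/\pi$. Take for $(Y_\mu)$ the elements $\theta_lu^i$ with $0\le i<ne$. Define $(X_\mu)$ as in §3, using the reduced trace. Give the variable $x_{l,i}$ the weight $\gamma-\frac i{ne}$, where now $\gamma=\frac p{p-1}-\frac1{2ne}$. These weights satisfy (1).

Put $U(t)=\begin{pmatrix}0&1_{n-1}\\t&0\end{pmatrix}$. The $(a,b)$ entry of $U(t)^i$ is $t^{(i+a-b)/n}$ if this exponent is an integer, and is $0$ otherwise. Each $\mathbf Q_p$-algebra map $\rho:E\to L$ gives a representation $\iota:A\to M_n(L)$, with $\iota(x)=\operatorname{diag}(\rho\sigma^ax)_{a=1}^n$ for $x\in E$ and $\iota(u)=U(\rho(\pi))$. Put
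$$\xi_\rho(t)=\sum_{l,i}x_{l,i}\,\iota(\theta_l)\,U(t)^i .$$

For $1\le r\le n$, write the sum of the principal $r\times r$ minors of $\xi_\rho(t)$ as $\sum_mt^mP_m$, with $P_m\in\mathcal O[x]$. By the formula for $U(t)^i$, each monomial $x_{l_1,i_1}\cdots x_{l_r,i_r}$ of $P_m$ has $i_1+\dots+i_r=mn$. So $P_m$ has weight $r\gamma-m/e$.

Up to sign, $\sum_m\rho(\pi)^mP_m$ is a coefficient of the characteristic polynomial of $\sum x_\mu\iota(Y_\mu)$. It is therefore a $G$-invariant element of $L[x]=\mathrm{Sym}(\mathfrak g_L)$, and it is the symbol of its symmetrization, which is central. Subtract the scalar by which this central element acts and divide by $\rho(\pi)^m$. Proposition 2, with $s=r\gamma-m/e$, gives $\overline P_m\in I$. So $\bar\xi_\rho(t)$ is nilpotent at every point of the zero set of $I$.

Choose $f$ maps $\rho$ that induce the $f$ embeddings of the residue field of $K$. The maps $\rho\sigma^a$ then induce all $nf$ homomorphisms $\mathcal O_E/\pi\to k$. By the formula for $U(t)^i$, the $f$ matrices $\bar\xi_\rho(t)$ identify $\operatorname{Spec}(S\otimes_k\bar k)$ with $V^f$. The zero set of $I$ lies in $N^f$. Now (2) and Lemma 3 give $\mathrm{GK}(\Pi)\le ef\,n(n-1)/2$. ∎
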